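# Near-Optimal Dimensionality Reduction for $\ell_1$: Doubling and Minor-Free Metrics

Claude

*Autonomous unpublished manuscript*

## Abstract

Brinkman and Charikar showed that some $n$-point subsets of $\ell_1$ need distortion $\Omega(\sqrt{\log n/\log k})$ in $\ell_1^k$. Their example is planar, and Lee, Mendel and Naor gave a doubling one. We match this lower bound for both kinds of metrics, up to an additive $O((\log\log n)^2)$. For $k\ge\lceil\log_2 n\rceil^4$:

1. Every $n$-point subset of $\ell_1$ of doubling dimension $\kappa$ embeds into $\ell_1^k$ with distortion $O(\sqrt{\log n/\log k}+\kappa(\log\log n)^2)$.
2. Every $n$-vertex metric on a graph excluding a fixed minor embeds into $\ell_1^k$ with distortion $O(\sqrt{\log n/\log k}+(\log\log n)^2)$ times its distortion in $L_1$.

For doubling subsets of $\ell_1$ this determines the optimal distortion up to a constant factor for all $k$ up to $\exp(\log n/(\log\log n)^4)$. Together with the recent planar embedding theorem, it does the same for planar metrics.

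## 1 Introduction

Dimensionality reduction asks for a low-dimensional copy of a point set with approximately the same distances. In the Euclidean norm, $O(\log n)$ dimensions suffice for $n$ points [JL84]. The $1$-norm is harder. Linear oblivious maps need very large dimension, and Li, Woodruff and Yasuda [LWY21] gave exponentially improved constructions in that model.

We consider arbitrary maps, which may be nonlinear and may depend on the points. Even these are limited: some $n$-point subsets of $\ell_1$ need $n^{\Omega(1/D^2)}$ dimensions for distortion $D$ [BC05, LN04]. Equivalently,

$$D=\Omega\Big(\sqrt{\log n/\log k}\Big)\tag{1}$$

in dimension $k$. Known upper bounds lie at the two ends of this curve. Distortion $1+\varepsilon$ is possible in dimension $O(n/\varepsilon^2)$ [NR10], and distortion $O(\sqrt{\log n})$ is possible in dimension $O(\log n)$ [CNR24]. Whether (1) is correct in between is a long-standing question; see the survey [Nao18]. We study it for the two classes from which the lower bounds come.

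**Doubling sets.** A metric has doubling dimension at most $\kappa$ if every ball is covered by $2^\kappa$ balls of half the radius. The bound (1) holds for subsets of $\ell_1$ with $\kappa=O(1)$ [LMN05]. Such sets embed into Hilbert space, and hence into $\ell_1^{O(\log n)}$, with distortion $O(\sqrt{\log n})$ [GKL03].

**Planar and minor-free metrics.** The example of [BC05] is the diamond graph, which is planar. Minor-free metrics also have Euclidean distortion $O(\sqrt{\log n})$ [Rao99].

To our knowledge, no published bound improves on $O(\sqrt{\log n})$ for either class when $k=n^{o(1)}$.

### 1.1 Our Results

Let $c_p(X)$ be the least distortion of $X$ in $L_p$. Throughout, $n\ge16$ and $L=\lceil\log_2n\rceil$. The first two theorems follow from Theorem 3.1 and the two lemmas of Section 4.

**Theorem 1.1 (Doubling metrics).** *Let $X$ be an $n$-point metric of doubling dimension at most $\kappa$, where $\kappa\ge1$. For every $k\ge L^4$, it embeds into $\ell_1^k$ with distortion*
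$$O\Big(c_1(X)\big(\sqrt{\log n/\log k}+\kappa(\log\log n)^2\big)\Big).$$
*The implied constant is absolute.*

**Theorem 1.2 (Minor-free metrics).** *The same bound holds for the shortest-path metric of a connected, positively weighted, $n$-vertex $K_h$-minor-free graph, with $\kappa$ depending only on $h$.*

For example, at $k=\exp(\sqrt{\log n})$ the distortion for a doubling subset of $\ell_1$ drops from $O((\log n)^{1/2})$ to the optimal $O((\log n)^{1/4})$. Combining the theorems with (1) gives the following. For planar metrics we use $c_1(X)=O(1)$, from the preprint [Ope26a].

**Corollary 1.3 (Tight trade-off).** *Consider either $n$-point subsets of $\ell_1$ whose doubling dimension is at most a fixed $\kappa\ge 3$, or $n$-vertex planar metrics. There are constants $C,c>0$ such that, for*
$$C(\log\log n)^2\le D\le c\sqrt{\log n/\log\log n},$$
*the worst-case dimension needed for distortion $D$ in $\ell_1$ is $n^{\Theta(1/D^2)}$.*

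The same construction matches, up to the additive term, the $\Omega(\sqrt{(p-1)\log n})$ lower bound of [LN04, LMN05] for $L_p$.

**Corollary 1.4.** *In the setting of either theorem, for $1<p\le2$,*
$$c_p(X)=O\Big(c_1(X)\big(\sqrt{(p-1)\log n}+\kappa(\log\log n)^2\big)\Big).$$

The results have two limits. The additive term means that they say nothing about constant distortion. We also do not show that (1) is tight for arbitrary subsets of $\ell_1$.

### 1.2 Our Techniques

It suffices to find one random function $f:X\to\mathbb R$ that is $O(K)$-Lipschitz and satisfies
$$\delta\, d(x,y)\lesssim\mathbb E|f(x)-f(y)|\lesssim d(x,y),\qquad K=n^{O(\delta^2)}.$$
About $K\operatorname{polylog}n$ independent copies then give distortion $O(1/\delta)$.

A natural attempt is to assign a separate function to each block of $\log K$ distance scales. A short edge then pays once per block, and $\log n/\log K$ appears without the square root. We need to separate points at every scale while charging each edge only once.

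**Ingredient 1: Reweighting cuts.** Write the $\ell_1$ metric as a weighted sum of cuts, so that $X\subseteq\{0,1\}^I$, and start with the linear function $\sum_iw_ix_i$. Distance to a fixed point of the cube is also linear. Adding a small random multiple of a maximum of such functions therefore multiplies each $w_i$, locally, by a mean-one random factor. Expected edge lengths do not change, and second moments grow by only about $1+\delta^2$ per scale. On the diamond graph, this amounts to moving the two middle vertices of every diamond by a $\pm\delta$ fraction of its height.

**Ingredient 2: Separated scales and randomized boundaries.** After a perturbation, the function is linear only on much smaller cells, so the next perturbation must skip a range of scales. This leaves windows in which we can guarantee nothing. We resolve this as [LWY21] resolve their badly concentrated sampling levels. We use a large branching factor, make the well-separated levels succeed with high probability, and place the levels at random. In our setting the reweighted distance of a pair itself drifts, so we choose the levels with fresh coins and argue at a stopping time.

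**Ingredient 3: Controlling the reweighted metric.** Reweighting can turn a doubling metric into a high-dimensional one, where separating points needs steep perturbations. However, linearity is needed only within tiny clusters. Between clusters we may follow the edges of a sparse graph. We isolate the property of this graph that survives every reweighting, and call the result a *scaffold*.

### 1.3 Additional Related Work

The closest earlier results are for subclasses of planar metrics. Brinkman, Karagiozova and Lee [BKL07] proved a polynomial dimension–distortion trade-off for series-parallel graphs, and we claim nothing new for that class. Trees embed with constant distortion in $O(\log n)$ dimensions [LMM13]. For fixed $1<p<\infty$, subpolynomial dimension suffices for every finite subset of $L_p$ [Ope26b]. That work also proceeds through a bounded random scalar function.

We use several known tools. The second-moment calculation mirrors the lower bound of [LN04]. Charging scales to volume growth comes from measured descent [KLMN05], and exponential shifts come from [MPX13]. Lemma 3.3 adapts the ball-growing analysis of [AGG+14]. Our notion of reach is a metric version of weak coloring numbers [KY03, BP25].

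## 2 Preliminaries

The letters $C,c$ denote positive absolute constants. We write $N_\sigma(x,r)$ for the number of points within $\sigma$-distance $r$ of $x$. The distance to the empty set is $\infty$.

Every $n$-point metric embeds into $\ell_1^{O(\log^2n)}$ with distortion $O(\log n)$ [Bou85, LLR95]. We also use the following two results.

**Theorem 2.1 ([CNR24, Theorem 1], for $\ell_1$ and counting measure).** *There are absolute constants $b,p_0\in(0,1/2)$ with the following property. For every finite $\ell_1$ metric $\sigma$ and $r>0$, there is a random set $Z$ such that, whenever $\sigma(x,y)\ge r$,*
$$\Pr\Big[x\in Z,\ \ \sigma(y,Z)\ge br/\sqrt{m_r(y)}\Big]\ge p_0,\qquad m_r(y):=1+\ln\frac{N_\sigma(y,r/b)}{N_\sigma(y,br)}.$$

Decreasing $b$ weakens the statement, so we take $b$ to be a power of two.

**Theorem 2.2 ([AG06]; see [Tho04] for planar graphs).** *For each $h$ there is $k_h$ with the following property. From any connected weighted $K_h$-minor-free graph one can delete at most $k_h$ paths, in rounds, so that every remaining component has at most half the vertices. Each path is a shortest path in the graph present at the start of its round.*

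An *$\eta$-shift* is a random variable $\min\{E,\eta\}$, where $E$ is exponential with rate $4\ln n/\eta$.

**Lemma 2.3 (Exponential shifts).** *Add independent $\eta$-shifts to at most $n$ fixed numbers. The largest result exceeds all the others by more than $\gamma$, except with probability $4\gamma\ln n/\eta+n^{-3}$.*

*Proof.* Some shift is truncated with probability at most $n^{-3}$. For the untruncated variables, condition on the winning index and on all other values. By memorylessness, the winning margin stochastically dominates an exponential of rate $4\ln n/\eta$. ∎

Given an ordered partition $A_1,A_2,\dots$ of a weighted graph, a vertex $x$ *reaches $A_j$ within length $R$* if some path of length at most $R$ joins $x$ to $A_j$ and avoids $A_1\cup\dots\cup A_{j-1}$.

**Definition 2.4 (Scaffold).** Let $\kappa\ge1$. A *$\kappa$-scaffold* for $(X,d)$ is a connected graph $G$ on $X$, together with edge lengths $\ell_\sigma$ for every metric $\sigma$ on $X$. Write $\hat\sigma$ for the shortest-path metric of $(G,\ell_\sigma)$. We require:

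- **(S1)** $\ell_\sigma(uv)\ge\sigma(u,v)$, and each $\ell_\sigma(uv)$ is an affine function of the $\sigma$-distances with nonnegative coefficients and constant term.
- **(S2)** $\hat d\le2^{12}d$.
- **(S3)** For every $\sigma\le nd$ and $s>0$, there is an ordered partition into sets of $\hat\sigma$-diameter at most $s$ such that, for all $t\ge1$, each vertex reaches at most $(tL)^\kappa$ parts within length $ts$.

By (S1), $\sigma\le\hat\sigma$, and $\sigma'\ge\sigma/2$ implies $\hat\sigma'\ge\hat\sigma/2$.

## 3 Embedding Metrics with a Scaffold

This section proves the following.

**Theorem 3.1.** *If $(X,d)$ has a $\kappa$-scaffold and $k\ge L^4$, then $X$ embeds into $\ell_1^k$ with distortion*
$$O\Big(c_1(X)\big(\sqrt{\log n/\log k}+\kappa(\log\log n)^2\big)\Big).$$

We may assume that $n$ exceeds any absolute constant. We may also assume $\kappa\le L$, since otherwise Bourgain's theorem suffices.

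Let $\alpha=c_1(X)=O(L)$. By the cut decomposition of $\ell_1$ metrics, we can identify $X$ with a subset of $\{0,1\}^I$, for a finite set $I$, and choose $w_i>0$ so that
$$d/\alpha\le\sigma_0\le d,\qquad\text{where }\sigma_0(x,y)=\sum_iw_i|x_i-y_i|.$$
For a positive vector $a\in\mathbb R^I$, put $\sigma_a(x,y)=\sum_iw_ia_i|x_i-y_i|$.

**Useful constants.**

| Constant | Role |
|---|---|
| $B$, the least power of two at least $L^3$ | Branching factor |
| $J=1+\log_2B$ | Scales per window |
| $P=B^{4\kappa}$ | Reachable parts |
| $\Lambda=64\ln(8P)=O(\kappa\log\log n)$ | Largest slope |
| $T=5+\lceil\ln n/\ln(B/2)\rceil$ | Number of steps |
| $\delta\in[1/n,\,1/(2J\Lambda)]$ | Perturbation size |
| $K=2\exp(C_1\delta^2\ln n)$ | Cap on weights |

The absolute constant $C_1$ is fixed in Lemma 3.5. For large $n$ we have $JT=O(\log n)$, $\Lambda\le B$ and $K\le n$.

**Proposition 3.2.** *There is a random $f:X\to\mathbb R$ such that, for all $x,y$,*
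$$|f(x)-f(y)|\le CKd(x,y)\ \text{ always},\qquad c\delta\,\sigma_0(x,y)\le\mathbb E|f(x)-f(y)|\le Cd(x,y).$$

### 3.1 Perturbing one cell

Fix a metric $\sigma=\sigma_a\le nd$, a set $V\subseteq X$ and a radius $R$. Put
$$s=R/B^2,\qquad\varepsilon=R/B^3,\qquad\mathcal W=\{R,R/2,\dots,R/B\}.$$

**Small clusters.** Give each $z\in X$ an independent $(s/2)$-shift $\nu_z$. Assign $x$ to the $z$ maximizing $\nu_z-\hat\sigma(x,z)$. Here and below, ties are broken by a fixed order. The resulting clusters have $\hat\sigma$-diameter at most $s$. Let $Q(x)$ be the cluster of $x$.

Form a graph $H$ from $(G,\ell_\sigma)$ by adding a *shortcut* of length $\sigma(u,v)+\varepsilon$ between every two points of the same cluster. Its shortest-path metric $\rho$ satisfies $\sigma\le\rho\le\hat\sigma$.

**Lemma 3.3 (Separating in $H$).** *Fix the clusters and $r\in\mathcal W$. There is a random set $Z$ such that, whenever $\sigma(x,y)\ge r$,*
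$$\Pr[x\in Z,\ \rho(y,Z)\ge r/\Lambda]\ge3/16.$$

*Proof.* Take the partition $(A_j)$ of (S3) at scale $s$. Let $A_j'$ consist of the points within $\hat\sigma$-distance $s$ of $A_j$ that lie in no earlier $A'_{j'}$. These sets partition $X$ and have $\hat\sigma$-diameter at most $3s$.

Suppose $y$ reaches $A_j'$ in $H$ within length $R$. Replace each shortcut on the path, which has length at least $\varepsilon$, by a $G$-path of length at most $s=B\varepsilon$. Then append a $G$-path of length at most $s$ ending in $A_j$. Every vertex of the new walk is within $\hat\sigma$-distance $s$ of the original path, so the walk avoids $A_1,\dots,A_{j-1}$. Its length is at most $(B^3+1)s$. Hence $y$ reaches at most $((B^3+1)L)^\kappa\le P$ of the sets $A_j'$ within length $R$.

Let $H_j$ be $H$ with $A_1',\dots,A_{j-1}'$ deleted. Draw independent exponentials $E_j$ of rate $4\ln(8P)/r$. Grow a ball of radius $\min\{E_j,r/4\}$ around $A_j'$ in $H_j$, and assign each point to the first ball containing it. The resulting classes have $\sigma$-diameter at most $3s+r/2<r$.

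Let $Y$ be the $\rho$-ball of radius $r/\Lambda$ around $y$, and let $j^*$ be the first index with $A'_{j^*}\cap Y\ne\emptyset$. For $j\le j^*$, the set $Y$ lies in $H_j$ and has diameter at most $2r/\Lambda$ there. Let $\beta_j$ be the distance from $A_j'$ to $Y$ in $H_j$. Call $j\le j^*$ *relevant* if $\beta_j\le r/4$. The vertex $y$ reaches each relevant part within length $R$, so at most $P$ indices are relevant. With probability at least $7/8$, none of their radii is truncated.

Scan the relevant indices in order until $E_j\ge\beta_j$. This happens by $j^*$. By memorylessness, $E_j\ge\beta_j+2r/\Lambda$ with probability $e^{-1/8}\ge7/8$. So with probability at least $3/4$, the first ball that meets $Y$ contains $Y$.

Finally, put each class into $Z$ independently with probability $1/2$. The points $x$ and $y$ lie in different classes, which gives the claim. ∎

**A function for each scale.** For each $r\in\mathcal W$, draw $Z_r$ from Theorem 2.1 or from Lemma 3.3, each with probability $1/2$. Set $\lambda_r(v)=\min\{\Lambda,\sqrt{m_r(v)}\}$ and
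$$h_r(x)=\max_{v\in X}\ \lambda_r(v)\min\big\{\rho(x,Z_r),\ (br/2-\sigma(x,v))_+\big\}.$$
Then $0\le h_r\le\Lambda R/4$, and $h_r$ is $\Lambda$-Lipschitz for $\rho$. If $\sigma(x,y)\ge r$, then with probability at least $c$ we have $x\in Z_r$ and $\rho(y,Z_r)\ge br/\lambda_r(y)$. Taking $v=y$ gives
$$\Pr[h_r(x)=0,\ h_r(y)\ge br/2]\ge c.\tag{2}$$

For a cluster $Q$, let $\lambda_{r,Q}=\max\{\lambda_r(v):\sigma(v,Q)\le br/2\}$. Terms with any other $v$ vanish on $Q$. Using the shortcuts,
$$|h_r(x)-h_r(z)|\le\lambda_{r,Q}(\sigma(x,z)+\varepsilon)\qquad(x,z\in Q).\tag{3}$$

**Making it locally linear.** Draw independent $\varepsilon$-shifts $\nu_{r,z}$. For $x\in Q$, define
$$p_r(x)=\max_{z\in Q}\big\{h_r(z)+\lambda_{r,Q}(\nu_{r,z}-\sigma(x,z))\big\},$$
and call the maximizer the *$r$-winner* of $x$. By (3),
$$h_r\le p_r\le h_r+2\Lambda\varepsilon\le\Lambda R.\tag{4}$$
The perturbation at scale $r$ is
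$$\phi_r(x)=\min\big\{p_r(x),\ \ h_r(x)+\Lambda\hat\sigma(x,X\setminus Q(x)),\ \ \Lambda\hat\sigma(x,X\setminus V)\big\}.$$

A point $x$ *survives* if $\hat\sigma(x,X\setminus V)\ge R$ and $\hat\sigma(x,X\setminus Q(x))\ge2\varepsilon$. Partition the survivors by their cluster and by their $r$-winners for all $r\in\mathcal W$. The resulting sets are the *children* of $V$.

**Lemma 3.4 (One step).** *The following hold.*

1. *We have $0\le\phi_r\le\Lambda\min\{R,\hat\sigma(\cdot,X\setminus V)\}$, and $\phi_r$ is $2\Lambda$-Lipschitz for $\hat\sigma$.*
2. *On a child with cluster $Q$ and winners $z_r$, the function $\phi_r+\lambda_{r,Q}\,\sigma(\cdot,z_r)$ is constant. For every $y$ in the child,*
$$\sum_{r\in\mathcal W}\lambda_{r,Q}^2\le J+C\ln\frac{N_\sigma(y,BR)}{N_\sigma(y,R/B^2)}.$$
3. *If $\hat\sigma(y,X\setminus V)\ge2R$, then the $\hat\sigma$-ball of radius $R/B^4$ around $y$ lies in one child, except with probability $q=CJ\ln n/B$.*
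4. *If $\hat\sigma(y,X\setminus V)\ge R$, $r\in\mathcal W$ and $\sigma(x,y)\ge r$, then $\mathbb E|\phi_r(x)-\phi_r(y)|\ge cr$.*

*Proof.* (1) The size bound follows from (4). Let $\psi$ be the minimum of the first two terms defining $\phi_r$. It is $2\Lambda$-Lipschitz on each cluster. For $x,y$ in different clusters,
$$\psi(x)\le h_r(x)+\Lambda\hat\sigma(x,y)\le h_r(y)+2\Lambda\hat\sigma(x,y)\le\psi(y)+2\Lambda\hat\sigma(x,y).$$
The third term is $\Lambda$-Lipschitz.

(2) By (4), $\phi_r=p_r$ at survivors, which gives the first claim. If $\sigma(v,Q)\le br/2$, then $\sigma(v,y)\le br/2+s\le3br/4$. Hence
$$\lambda_{r,Q}^2\le1+\ln\frac{N_\sigma(y,2r/b)}{N_\sigma(y,br/4)}.$$
Summing over $r$ counts each dyadic growth ratio at most $\log_2(8/b^2)$ times. All radii involved lie between $R/B^2$ and $BR$.

(3) Apply Lemma 2.3 with margin $6\varepsilon$. Except with probability $O(\ln n/B)$, the $\hat\sigma$-ball of radius $3\varepsilon$ around $y$ lies in $Q(y)$. In that case every point within $R/B^4$ of $y$ survives. For each $r$, apply the lemma with margin $2R/B^4$ to the numbers $h_r(z)/\lambda_{r,Q}-\sigma(y,z)$. Except with probability $O(\ln n/B)$, all these points have the same $r$-winner. Take a union bound over $r$.

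(4) On the event in (2), we have $\phi_r(y)\ge h_r(y)\ge br/2$ and $\phi_r(x)\le2\Lambda\varepsilon\le br/4$. ∎

### 3.2 The embedding

We first handle pairs with $\Delta\le\sigma_0(x,y)\le n\Delta$, for a fixed $\Delta>0$. Put $R_t=n\Delta B^{4-t}$.

Toss fair coins $\omega_0,\dots,\omega_{T-1}$, and let coins with negative index be zero. Step $t$ is *active* if
$$\omega_t=1,\qquad\omega_{t-1}=\dots=\omega_{t-4}=0.$$
Active steps are therefore at least five apart. These are the randomized boundaries.

We maintain a function $f_t$ and a family of disjoint *cells*. Each cell $V$ carries a vector $u\in(0,K)^I$ with
$$f_t(x)-f_t(y)=\sum_iw_iu_i(x_i-y_i)\qquad(x,y\in V).\tag{5}$$
Initially $f_0(x)=\sum_iw_ix_i$, and the only cell is $X$, with $u=\mathbf1$.

An inactive step changes nothing. At an active step $t$, process each cell independently:

1. Set $a_i=\min\{u_i,K-u_i\}$. Run Section 3.1 with $\sigma=\sigma_a$ and $R=R_t$.
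2. Draw independent uniform signs $\chi_r$, and add $\Phi=\delta\sum_{r\in\mathcal W}\chi_r\phi_r$ to $f_t$.
3. Replace $V$ by its children. A child with cluster $Q$ and winners $z_r$ receives the vector
$$u_i'=u_i+a_i\,\delta\sum_{r\in\mathcal W}\chi_r\lambda_{r,Q}(2z_{r,i}-1).\tag{6}$$

Points of $V$ that lie in no child *retire*. The function $\Phi$ vanishes outside $V$, so the values at retired points never change again.

Since $|x_i-z_i|=z_i+(1-2z_i)x_i$ on the cube, Lemma 3.4(2) shows that (5) is preserved. Since $\delta J\Lambda\le1/2$, we also have
$$|\Phi|\le\tfrac12\min\{R_t,\hat\sigma(\cdot,X\setminus V)\},\qquad|\Phi(x)-\Phi(y)|\le\hat\sigma(x,y),\qquad|u_i'-u_i|\le a_i/2.\tag{7}$$
In particular, each $u_i$ and each $a_i$ changes by a factor in $[1/2,3/2]$.

The output is $g=f_T-f_0$. It satisfies $|g|\le R_0\le n^2\Delta$.

**Notation for the analysis.** Let $\mathcal F_t$ record all randomness before step $t$. Let $u_t^y$ be the vector of the cell containing $y$ at time $t$, frozen once $y$ retires. Let $\sigma_t^y$ be the corresponding metric $\sigma_a$. The children do not depend on the signs. Thus both $u_t^y$ and $f_t(y)$ are martingales.

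### 3.3 Bounding the weights

**Lemma 3.5.** *For every stopping time $\theta\le T$ and all $x,y$, we have $\mathbb E\,\sigma^y_\theta(x,y)\ge\sigma_0(x,y)/2$.*

*Proof.* Suppose step $t$ is active and $y$ has not retired. With $\sigma=\sigma_t^y$, set
$$v_t=\delta^2\Big(J+C\ln\frac{N_\sigma(y,BR_t)}{N_\sigma(y,R_t/B^2)}\Big).$$
Otherwise set $v_t=0$. By (6), Lemma 3.4(2) and $a_i\le u_i$,
$$\mathbb E\big[(u^y_{t+1,i})^2\mid\mathcal F_t,\omega_t\big]\le(1+v_t)(u^y_{t,i})^2.$$

At the next active step $t'\ge t+5$, the metric is at least $\sigma/2$. Its ball of radius $BR_{t'}$ around $y$ is therefore contained in the $\sigma$-ball of radius $R_t/B^2$. The logarithms telescope, and on every outcome
$$\sum_tv_t\le\delta^2(JT+C\ln n)\le C_1\delta^2\ln n.$$
This fixes $C_1$.

The process $(u^y_{t,i})^2\exp(-\sum_{t'<t}v_{t'})$ is a supermartingale. Hence $\mathbb E(u^y_{\theta,i})^2\le K/2$, while $\mathbb Eu^y_{\theta,i}=1$. Now use $\min\{u,K-u\}\ge u-u^2/K$ and sum over $i$. ∎

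### 3.4 No expansion

**Lemma 3.6.** *For all $x,y$, we have $|g(x)-g(y)|\le CKd(x,y)$ and $\mathbb E|g(x)-g(y)|\le Cd(x,y)$.*

*Proof.* Fix a shortest $x$–$y$ path in $(G,\ell_d)$, and let $\Psi(u)$ be its length under $\ell_{\sigma_u}$. By (S1), $\Psi$ is affine with nonnegative coefficients. It bounds $\sigma_u(x,y)$, and it bounds $\hat\sigma_a(x,y)$ for every $a\le u$. By (S2), $\Psi(\mathbf1)\le Cd(x,y)$.

Let $\tau$ be the first time at which $x$ and $y$ are not in a common cell, or $T$ if there is no such time. They share a cell at time $\tau-1$, so (5) and (7) give
$$|f_\tau(x)-f_\tau(y)|\le2\Psi(u^x_{\tau-1})\le4\Psi(u^x_\tau).$$

We claim that the value at $x$ changes by at most $\Psi(u_\tau^x)$ after time $\tau$. We may assume that $x$ lies in a cell $V$ with $y\notin V$, and that there is a next active step $t$. At that step,
$$\beta:=\hat\sigma(x,X\setminus V)\le\Psi(u_\tau^x).$$
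The step changes the value by at most $\beta/2$. The point $x$ survives only if $R_t\le\beta$, and then all later steps contribute at most $\sum_{t'>t}R_{t'}/2\le\beta/2$. This proves the claim, and the same argument applies to $y$. Therefore
$$|g(x)-g(y)|\le\sigma_0(x,y)+5\Psi(u^x_\tau)+\Psi(u^y_\tau).$$
Each $\Psi$ term is at most $K\Psi(\mathbf1)$, and has mean $\Psi(\mathbf1)$ by optional stopping. ∎

### 3.5 No contraction

**Lemma 3.7.** *If $\Delta\le\sigma_0(x,y)\le n\Delta$, then $\mathbb E|g(x)-g(y)|\ge c\delta\,\sigma_0(x,y)$.*

*Proof.* We follow the cell of $y$. Let $\theta$ be the first time $t$ with $\sigma_t^y(x,y)\ge R_{t+5}$. Since $\sigma^y_t(x,y)\ge2^{-t}\Delta$, we have $\theta\le T-5$. The distance starts at most $R_4$ and grows by at most $3/2$ per step, so
$$R_{\theta+5}\le\sigma_\theta^y(x,y)<2R_{\theta+4}.\tag{8}$$

**Staying inside a cell.** Call $y$ *safe* at time $t$ if the containment in Lemma 3.4(3) held for $y$ at every earlier active step. If $y$ is safe and step $t$ is active, then its cell satisfies
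$$\hat\sigma(y,X\setminus V)\ge2R_t.\tag{9}$$
This is trivial at the first active step. Otherwise the previous active step $t''\le t-5$ left a margin of $R_{t''}/B^4\ge BR_t$, and reweighting at most halved it.

Let $\mathcal E_t$ be the event that $t<\theta$ and $y$ ceases to be safe at step $t$. It is $\mathcal F_{t+1}$-measurable. By (9) and Lemma 3.4(3), $\Pr[\mathcal E_t\mid\mathcal F_t]\le q$. Using $a\le u$ and optional stopping,
$$\mathbb E\big[\sigma^y_\theta(x,y)\mathbf1_{\mathcal E_t}\big]\le\mathbb E\big[\sigma_{u^y_{t+1}}(x,y)\mathbf1_{\mathcal E_t}\big]\le\tfrac32q\,\sigma_0(x,y).$$
Since $Tq=O(L^2/B)\le1/6$, Lemma 3.5 gives
$$\mathbb E\big[\sigma^y_\theta(x,y)\,\mathbf1\{y\text{ is safe at time }\theta\}\big]\ge\sigma_0(x,y)/4.\tag{10}$$

**Hitting the window.** Independently of $\mathcal F_\theta$, with probability $1/32$ we have
$$\omega_\theta=\dots=\omega_{\theta+3}=0,\qquad\omega_{\theta+4}=1.$$
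On this event nothing changes before step $\theta+4$, and that step is active. By (8), its window contains a scale $r$ with $r\le\sigma^y_\theta(x,y)<2r$.

Suppose also that $y$ is safe. Average over the single sign $\chi_r$ of its cell, using $\mathbb E|A+\chi A'|\ge|A'|$. By (9) and Lemma 3.4(4), the conditional expectation of
$$\big|(f_{\theta+5}-f_0)(x)-(f_{\theta+5}-f_0)(y)\big|$$
is at least $c\delta\,\sigma^y_\theta(x,y)$. This holds whether or not $x$ lies in the cell.

The absolute value of a martingale is a submartingale, so the expectation at time $T$ is at least that at time $\theta+5$. We conclude by (10). ∎

### 3.6 Combining the bands and sampling

*Proof of Proposition 3.2.* Given $g$ for the band $\Delta$, let $U\subset\mathbb R$ be the union of the intervals between $g(x)$ and $g(y)$ over all pairs with $d(x,y)\le\Delta/n^6$. By Lemma 3.6, $U$ has measure at most $C\Delta/n^3$. Define
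$$g_\Delta(x)=\int_0^{g(x)}\mathbf1\{z\notin U\}\,dz.$$
This increases no difference and decreases each by at most $C\Delta/n^3$. As $\delta\ge1/n$, Lemmas 3.6 and 3.7 still hold for $g_\Delta$. Moreover $|g_\Delta|\le n^2\Delta$, and $g_\Delta(x)=g_\Delta(y)$ whenever $d(x,y)\le\Delta/n^6$.

Let $f=\sum_\Delta\pm g_\Delta$, with independent signs, over the integer powers of $n$ whose bands contain a pair. Fix $x,y$.

- Terms with $\Delta\ge n^6d(x,y)$ contribute nothing.
- Terms with $n^2\Delta\le d(x,y)$ contribute at most $4d(x,y)$ in total.
- At most eight terms remain, and Lemma 3.6 applies to each.

This proves both upper bounds. For the lower bound, average over the sign of a band containing the pair. ∎

*Proof of Theorem 3.1.* Take
$$\delta=\min\Big\{\frac1{2J\Lambda},\ \sqrt{\frac{\ln k}{8C_1\ln n}}\Big\},$$
so that $K\le2k^{1/8}$. Use $k$ independent copies of $f/k$ as coordinates.

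For each pair, $|f(x)-f(y)|/d(x,y)$ lies in $[0,CK]$ and has mean in $[c\delta/\alpha,C]$. By Chernoff bounds and a union bound, all empirical means are within a factor of two of their expectations with positive probability, provided $k\ge CK\alpha\delta^{-1}\ln n$. This holds because $\alpha\delta^{-1}\ln n=O(L^3\log^2L)$ and $k^{7/8}\ge L^{7/2}$. The distortion is $O(\alpha/\delta)$. ∎

*Proof of Corollary 1.4.* If $\kappa>L$, use Bourgain's theorem. Otherwise take $\delta=\min\{1/(2J\Lambda),((p-1)\ln n)^{-1/2}\}$, so that $K^{1-1/p}=O(1)$. View $f$ as a map into $L_p$ of the probability space. Its increments are bounded below by their $L_1$ norms, and above by $(CK)^{1-1/p}C^{1/p}d=O(d)$. ∎

## 4 Constructing Scaffolds

### 4.1 Minor-free metrics

**Lemma 4.1.** *The metric of a connected weighted $K_h$-minor-free graph has an $O_h(1)$-scaffold.*

*Proof.* Use the graph itself, with $\ell_\sigma(uv)=\sigma(u,v)$. Conditions (S1) and (S2) are immediate.

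For (S3), apply Theorem 2.2 recursively with lengths $\ell_\sigma$. In each round, every current component loses at most $k_h$ of its shortest paths. No vertex remains after $O(k_hL)$ rounds. Split each deleted path, by arc length, into half-open intervals of length $s$. Order the intervals by round, and assign each vertex to the first interval containing it.

A path from $x$ to a part of a given round, avoiding earlier parts, stays in the component containing $x$ at that round. Two vertices on a shortest path of this component, both within $ts$ of $x$ in the component, are within $2ts$ along the path. So $x$ reaches at most $2t+2$ parts on each path, and $O(k_h^2tL)$ parts in total. ∎

### 4.2 Doubling metrics

Here we add to each edge a small share of the reweighted distances above it in a net hierarchy. This prevents cheap paths from traveling far through fine levels.

**Lemma 4.2.** *A metric of doubling dimension at most $\kappa$, where $\kappa\ge1$, has an $O(\kappa)$-scaffold.*

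*Proof.* **The hierarchy.** Rescale so that all distances exceed $1$. Let $X_0=X$, and let $X_{j+1}$ be a maximal $2^{j+1}$-separated subset of $X_j$. Give each point of $X_j$ a nearest parent in $X_{j+1}$. The descendants of a point of $X_j$ form a *level-$j$ cluster* and lie within $2^{j+1}$ of that point. Let $m$ be the first level with a single cluster.

A singleton is its own *leader*. A cluster at a higher level inherits the leader of a largest child. Let $\pi_j(u)$ be the leader of the level-$j$ cluster containing $u$, and let $\mathcal L_j$ be the set of level-$j$ leaders. Then:

- $\mathcal L_{j+1}\subseteq\mathcal L_j$, and $\pi_j\pi_i=\pi_{\max\{i,j\}}$.
- $d(u,\pi_ju)\le2^{j+2}$ and $d(\pi_ju,\pi_{j+1}u)\le2^{j+3}$.
- For each $u$, at most $L$ indices have $\pi_ju\ne\pi_{j+1}u$, since each change at least doubles the cluster size.
- For $z\ge2$, a ball of radius $z2^j$ contains $z^{O(\kappa)}$ points of $\mathcal L_j$, by packing in $X_j$.

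**The graph.** Join $u,v\in\mathcal L_j$ whenever $d(u,v)\le2^{j+4}$. If $2^{j-1}<d(x,y)\le2^j$, ascending from both points to level $\min\{j,m\}$ and crossing gives a path of $d$-length at most $64d(x,y)$.

Put $\bar\sigma=\sigma+d$ and $\bar\sigma_j(u)=\bar\sigma(\pi_ju,\pi_{j+1}u)$. Define
$$\ell_\sigma(uv)=\bar\sigma(u,v)+\frac1L\sum_{j<m}\min\Big\{1,\frac{d(u,v)}{2^j}\Big\}\big(\bar\sigma_j(u)+\bar\sigma_j(v)\big).$$
Condition (S1) holds. Each endpoint contributes at most $L$ nonzero terms, so $\ell_d(uv)\le34d(u,v)$. This gives (S2).

**Two estimates.** Let $S_i(u)=\sum_{j<m}\min\{1,2^{i-j}\}\bar\sigma_j(u)$. The edge from $\pi_lu$ to $\pi_{l+1}u$, if these differ, has length at most
$$\bar\sigma_l(u)+\sum_{j\ge l}2^{l+4-j}\bar\sigma_j(u).$$
Summing over $l<i$ gives
$$\hat\sigma(u,\pi_iu)\le33S_i(u).\tag{11}$$
If $u\notin\mathcal L_i$, every edge $uv$ has $d(u,v)\le2^{i+3}$. Comparing term by term,
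$$\ell_\sigma(uv)\ge\frac{d(u,v)\,S_i(u)}{2^{i+3}L}.\tag{12}$$

**The partition.** Fix $\sigma\le nd$ and $s>0$. Let $i(u)$ be the largest $i\le m$ with $\hat\sigma(u,\pi_iu)\le s/2$. The parts are the nonempty sets
$$A_{i,v}=\{u:i(u)=i,\ \pi_iu=v\},$$
ordered by decreasing $i$. Each has $\hat\sigma$-diameter at most $s$. By maximality of $i(u)$, the index $i$ is the highest level at which $v$ is a leader. So $v$ determines the part.

There is one part at level $m$. Suppose $x$ reaches $A_{i,v}$ within length $ts$, where $i<m$. Every vertex $u$ on the path has $i(u)\le i$, so $\hat\sigma(u,\pi_{i+1}u)>s/2$. Hence $u\notin\mathcal L_{i+1}$, and $S_{i+1}(u)>s/66$ by (11). By (12), the path has $d$-length $O(2^itL)$, so $d(x,v)=O(2^itL)$. Thus $x$ reaches $(tL)^{O(\kappa)}$ parts at each level.

It remains to sum over levels. Since $\sigma\le nd$, we have $S_{i+1}(u)\le CnL2^i$. A reached level $i<m$ must therefore satisfy $2^i\ge s/(CnL)$, and only $O(L)$ such levels have $2^i\le s$.

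For the remaining levels, let $i_0\ge0$ be least with $2^{i_0}>s$. All their leaders belong to $\mathcal L_{i_0}$. Since $d\le\hat\sigma$, the leader of a reached part is within $(t+1)s$ of $x$. These levels therefore contribute $(2t)^{O(\kappa)}$ parts altogether. This proves (S3). ∎
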